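\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Smooth skew products of quadratic polynomials over circle expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D25, 37C40, 37E05}
\maketitle

\begin{abstract}
We prove that a Viana map with any non-constant $C^3$ coupling function has two positive Lyapunov exponents almost everywhere, and that $C^2$ suffices when the base has degree at least four. The quadratic map may be any Collet--Eckmann map with subexponential recurrence. The exponents are bounded below independently of the size of the coupling.
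\end{abstract}

\section{Introduction}

This paper concerns skew products of a quadratic map over an expanding circle map, with a coupling function of finite smoothness. Let $f(x)=a-x^2$ with $a\in(1,2)$, and write $c_n=f^n(0)$ and $D_n=(f^n)'(c_1)$. We assume the Collet--Eckmann condition and subexponential recurrence:
\begin{equation}\label{eq:CE}
\liminf_{n\to\infty}\frac1n\log|D_n|>0,\qquad \lim_{n\to\infty}\frac1n\log|c_n|=0 .
\end{equation}
Both hold if $0$ is strictly pre-periodic. Let $d\ge2$ be an integer, and put
$$r=2\ \text{ if } d\ge4,\qquad r=3\ \text{ if } d\in\{2,3\}.$$
Let $\phi$ be a non-constant $C^r$ function on $\T=\R/\mathbb Z$. For $\alpha>0$ consider
$$F(\theta,x)=(d\theta,\ f(x)+\alpha\phi(\theta)),\qquad F^n(\theta,x)=(d^n\theta,\ f_n(\theta,x)).$$

Viana \cite{V} introduced these maps. He obtained two positive Lyapunov exponents almost everywhere for small $\alpha$, when $0$ is strictly pre-periodic, $d\ge16$ and $\phi(\theta)=\sin2\pi\theta$. Buzzi, Sester and Tsujii \cite{BST} reached all $d\ge2$. Huang and Shen \cite{HS} then allowed every non-constant real analytic $\phi$, and left open the case of smooth $\phi$ with non-flat critical points. Other base maps are treated in \cite{Sch,GS,Gao}, and critical points of higher order in \cite{HMS}. In particular, Gao \cite{Gao} handles a quadratic base, a polynomial coupling of odd degree and a set of parameter pairs of positive measure.

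We answer the question of Huang and Shen, with no condition on the critical points of $\phi$.

\begin{thm}\label{thm:main}
Let $f,d,\phi$ be as above. There are $\chi_0>0$ and $\alpha_0>0$ such that, for every $\alpha\in(0,\alpha_0)$,
$$\liminf_{n\to\infty}\frac1n\log|\partial_xf_n(\theta,x)|\ge\chi_0$$
for Lebesgue almost every $(\theta,x)\in\T\times\R$. In particular, $F$ has two positive Lyapunov exponents almost everywhere.
\end{thm}

The bound $\chi_0$ does not depend on $\alpha$, whereas the proof in \cite{HS} gives $M/\log(1/\alpha)$ for any fixed $M$. We do not treat perturbations of $F$, for which \cite{V,BST,HS} also state results. We do not know whether the theorem holds for $C^1$ or Lipschitz $\phi$.

The earlier proofs rest on the non-flatness of every high iterate of a horizontal curve. This fails here: if $\phi$ is constant on $[0,1/d]$, some iterates stay horizontal forever. We show instead that flat curves are rare. To first order in $\alpha$, a derivative of such a curve is a random series of the type that describes solenoidal attractors \cite{Ts}. Its value carries so much information about the digits of $\theta$ that few digit strings can lead to a curve which is flat at $x=0$. The information is measured in Proposition~\ref{prop:entropy}, using Hochman's inverse theorem \cite{Ho}. Ren \cite{Ren} applied that theorem to solenoidal attractors with analytic data, and Li, Pan, Tong and Xu \cite{LPTX} use related methods for repellers of finite smoothness. The use of admissible curves and returns comes from \cite{V}, and the comparison of $\theta$ with $\theta+d^{-k}$ in \S\ref{sub:early} is adapted from \cite{V,HS}.

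Avila and Moreira \cite{AM} proved that almost every quadratic map without an attracting cycle is Collet--Eckmann with polynomial recurrence. Hence we have the following consequence.

\begin{cor}
For almost every $a\in(1,2)$, either $f$ has an attracting cycle, or for every $d\ge2$ and every non-constant $C^3$ function $\phi$, the map $F$ has two positive Lyapunov exponents almost everywhere for all small $\alpha>0$.
\end{cor}

\emph{Note.} We may assume $|\phi|\le1$. Let $x_*=(1+\sqrt{1+4a})/2\in(a,2)$. Fix a symmetric compact interval $B\subset(-x_*,x_*)$ containing $[-a,a]$ in its interior. Then $f(B)\subset\operatorname{int}B$, so $F$ maps $\T\times B$ into itself for small $\alpha$. Also $|f'|<4$ on $B$ and $|f'|>2$ off $B$. An \emph{$\alpha$-orbit} is a sequence $(x_j)$ in $B$ with $|x_{j+1}-f(x_j)|\le\alpha$.

\emph{Note.} We write $l=r-1$ and $L=\log(1/\alpha)$. Constants $C,c>0$ may change from line to line and never depend on $\alpha$. The sign of $0$ is taken to be $+$.

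\section{Preliminaries}

By \eqref{eq:CE} and Singer's theorem, all cycles of $f$ are repelling, and $0$ is not periodic. For Singer's theorem, the minimum principle and Ma\~n\'e's theorem we refer to \cite{MS}.

\subsection{Domination}
The first lemma is essentially \cite[Lemma 3.1]{BST}.

\begin{lem}\label{lem:dom}
There is $R\in(1,2)$ such that, for small $\alpha\ge0$, every $\alpha$-orbit satisfies $\prod_{j=0}^{n-1}|f'(x_j)|\le CR^n$.
\end{lem}

\begin{proof}
The function $u(x)=x_*^2-x^2$ is bounded away from $0$ on $B$, and $u(f(x))=(x_*-a+x^2)u(x)$. Hence
$$\frac{f'(x)^2u(x)}{u(f(x))}=\frac{4x^2}{x_*-a+x^2}\le2x_*<4 .$$
Replacing $f(x_j)$ by $x_{j+1}$ costs a factor $1+O(\alpha)$. Now multiply over $j$.
\end{proof}

\subsection{Shadowing}
This subsection and the next are versions of the binding argument of \cite{BC} and of \cite[Lemmas 2.4, 2.5]{V}. Given $\eps\in(0,1/4]$ and a small $\rho>0$, let $N(\rho)$ be the least integer with $|D_{N(\rho)}|\ge\rho^{\eps-1}$. Then
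\begin{equation}\label{eq:N}
\tfrac12\log(1/\rho)\le N(\rho)\le C\log(1/\rho),
\end{equation}
with $C$ independent of $\eps$.

\begin{lem}\label{lem:shadow}
Let $\rho$ be small in terms of $\eps$, let $\alpha\le\rho$, and let $(x_j)$ be an $\alpha$-orbit with $x_0^2\le9\rho$. Then, for $1\le i\le N(\rho)+1$,
$$|c_i|\ge\rho^{\eps/4},\qquad |x_i-c_i|\le C\rho|D_{i-1}|\le\rho^{\eps/2}|c_i| .$$
In particular $|x_i|\ge\rho^{1/8}$ and $\prod_{j=1}^i|f'(x_j)|\ge|D_i|/2$.
\end{lem}

\begin{proof}
The first inequality follows from \eqref{eq:CE} and \eqref{eq:N}. The last one follows from the first and $|D_{i-1}|\le4\rho^{\eps-1}$. We prove the middle one by induction, starting from $|x_1-c_1|\le10\rho$. If it holds up to $i$, then $\prod_{j=1}^{k}(-x_j-c_j)$ is within a factor $2$ of $D_k$ for $k\le i$. Since
$$|(x_{j+1}-c_{j+1})+(x_j+c_j)(x_j-c_j)|\le\alpha,$$
we get $|x_{i+1}-c_{i+1}|\le20\rho|D_i|\sum_{j\ge0}|D_j|^{-1}$.
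\end{proof}

\subsection{Building expansion}
We recall an observation of Guckenheimer \cite{Gu}:
\begin{equation}\label{eq:G}
|f^n(x)|<|f^j(x)|\ \text{ for }0\le j<n\quad\Longrightarrow\quad|(f^n)'(x)|>1 .
\end{equation}
To see this, cut the orbit at its successive closest approaches to $0$. We may then assume that $x$ belongs to the bounded set
$$U=\{y:\ |f^n(y)|<|y|\le|f^j(y)|\ \text{ for }0<j<n\}.$$
On $U$ all these inequalities are strict, since $f^j(y)=\pm y$ implies $f^n(y)=f^{n-j}(y)$. So $U$ is open, and $f^n(y)=\pm y$ on its boundary. There $|(f^n)'|>1$, because cycles are repelling. As $f^n$ has no critical point in $U$, the minimum principle gives \eqref{eq:G}.

\begin{lem}\label{lem:exp}
There is $\lambda>1$ such that the following holds for small $\alpha$. If an $\alpha$-orbit satisfies $|x_j|\ge\sqrt\alpha$ for $0\le j<n$, then
$$\prod_{j=0}^{n-1}|f'(x_j)|\ge c\sqrt\alpha\,\lambda^n .$$
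If also $|x_n|\le3\sqrt\alpha$, the product is at least $c\lambda^n$.
\end{lem}

\begin{proof}
Fix a small $\delta>0$ such that $f(\delta)$ is not periodic. By Ma\~n\'e's theorem and compactness, the product over $m$ consecutive points of an $\alpha$-orbit outside $(-\delta,\delta)$ is at least $c(\delta)\lambda_1^m$, with $\lambda_1>1$. Suppose the next point lies in $(-\delta,\delta)$. For bounded $m$ and small $\alpha$, the product is then at least $1/2$, by \eqref{eq:G} and compactness. After decreasing $\lambda_1$, it is therefore at least $\lambda_1^m/4$ for all $m$.

If $\sqrt\alpha\le|x_j|<\delta$, apply Lemma~\ref{lem:shadow} with $\rho=x_j^2$ and $\eps=1/4$. For small $\delta$ and some $\lambda_2>1$,
$$\prod_{i=j}^{j+N(\rho)}|f'(x_i)|\ge\rho^{-1/4}\ge4\lambda_2^{N(\rho)+1}.$$
The product up to an intermediate time $j+t$ is at least $\sqrt\alpha|D_t|$. Moreover $|x_{j+t}|>3\sqrt\alpha$ for $1\le t\le N(\rho)+1$. Cut the orbit into pieces of these two kinds and multiply.
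\end{proof}

Let $\nu$ be an ergodic measure of $f|B$, with entropy $h(\nu)$ and exponent $\chi(\nu)=\int\log|f'|\,d\nu$. Then
\begin{equation}\label{eq:chi}
0\le\chi(\nu)\le\log R,\qquad h(\nu)\le\log R .
\end{equation}
The lower bound follows from \eqref{eq:G} if $0\in\operatorname{supp}\nu$, and from Ma\~n\'e's theorem otherwise. The upper bounds follow from Lemma~\ref{lem:dom} and Ruelle's inequality.

\section{Admissible curves}

\subsection{Derivatives of admissible curves}
Let $\Sigma=\{0,\dots,d-1\}$. For $\theta\in[0,1]$ and a finite or infinite word $w=(w_1,w_2,\dots)$ in $\Sigma$, put $\theta_0=\theta$ and $\theta_{-j}=(\theta_{-j+1}+w_j)/d$. For $u\in\Sigma^k$ we also write $\tau_u\theta=\theta_{-k}$. An \emph{admissible curve} is a function on $[0,1]$ of the form $X(\theta)=f_k(\tau_u\theta,x)$, with $k\ge0$, $u\in\Sigma^k$ and $x\in B$.

Fix such a curve and let $\theta$ be uniformly distributed in $[0,1)$. Put $(\theta_j,x_j)=F^j(\theta,X(\theta))$, and define digits $\omega_j\in\Sigma$ by $\theta_j=(\theta_{j+1}+\omega_j)/d$. Let $\cP_j$ be the partition into $d$-adic intervals of length $d^{-j}$. On each element of $\cP_j$, the point $\theta_j$ is uniformly distributed and $x_j=X_j(\theta_j)$ for an admissible curve $X_j$. We write
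$$\bar x_j=X_j(0),\qquad s_j^{(i)}=X_j^{(i)}(\theta_j)/\alpha,\qquad s_j=(s_j^{(1)},\dots,s_j^{(l)}),$$
and use the maximum norm for $s_j$. Differentiation gives, for the orders $i\le r$,
\begin{equation}\label{eq:rec}
\begin{aligned}
d\,s^{(1)}_{j+1}&=f'(x_j)s_j^{(1)}+\phi'(\theta_j),\\
d^2s^{(2)}_{j+1}&=f'(x_j)s_j^{(2)}+\phi''(\theta_j)-2\alpha(s_j^{(1)})^2,\\
d^3s^{(3)}_{j+1}&=f'(x_j)s_j^{(3)}+\phi'''(\theta_j)-6\alpha s_j^{(1)}s_j^{(2)}.
\end{aligned}
\end{equation}
Starting from a horizontal curve and using Lemma~\ref{lem:dom}, we find a constant $A$ such that every admissible curve satisfies $|X^{(i)}|\le A\alpha$ for $1\le i\le r$. In particular $|x_j-\bar x_j|\le A\alpha$.

\begin{lem}\label{lem:flat}
For $j\ge0$ and $0<t\le1$, the set where $|x_j|\le\alpha t$ and $|s_j|>t^{1/9}$ has measure at most $Ct^{1/9}$.
\end{lem}

\begin{proof}
Suppose $|Y''|\le A$ on $[0,1]$. Cut $[0,1]$ into $O(t^{-1/3})$ intervals on which $Y'$ varies by at most $t^{1/3}/2$. This shows that $\{|Y|\le t,\ |Y'|\ge t^{1/3}\}$ has measure at most $Ct^{1/3}$. Apply this to $Y=X_j/\alpha$. If $l=2$, apply it also to $Y=X_j'/\alpha$, with $t^{1/3}$ in place of $t$.
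\end{proof}

\subsection{A class of functions}
Let $\hat B$ be the compact space of backward $f$-orbits $\bx=(x_0,x_{-1},\dots)$ in $B$. We denote by $\sigma$ the shift, both on $\hat B$ and on $\Sigma^{\mathbb N}$. Invariant measures of $f|B$ are identified with those of $\sigma|\hat B$. Put $a_k(\bx)=\prod_{j=1}^kf'(x_{-j})$ and, for $1\le i\le r$,
$$S^{(i)}(\bx,\theta,w)=\sum_{j\ge1}d^{-ij}a_{j-1}(\bx)\,\phi^{(i)}(\theta_{-j}).$$
These functions are the first order approximations of the $s^{(i)}_j$. By Lemma~\ref{lem:dom} they are continuous on $\hat B\times[0,1]\times\Sigma^{\mathbb N}$, and $\partial_\theta S^{(i)}=S^{(i+1)}$ for $i<r$. Moreover,
\begin{equation}\label{eq:self}
S^{(i)}(\bx,\theta,w)=(\text{first $k$ terms})+d^{-ik}a_k(\bx)\,S^{(i)}(\sigma^k\bx,\theta_{-k},\sigma^kw).
\end{equation}
In the rest of this section a random $\theta$ is uniform, and a random $w$ has independent uniform letters, independent of $\theta$.

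\begin{lem}\label{lem:res}
There is a finite set $P_0\subset B$ with the following property. If $S^{(r)}(\bx,\theta,\cdot)$ is constant for each $\theta$, then $x_0\in P_0$.
\end{lem}

\begin{proof}
The function $\psi=\phi^{(r)}$ is non-constant. So there is an integer $n$, not divisible by $d$, such that the numbers $\psi_j=d^{-rj}\hat\psi(nd^j)$, $j\ge0$, are not all zero. For $k\ge0$, the function $e^{-2\pi in\theta_{-k-1}}$ is orthogonal to all functions of $\theta_{-k}$. If $S^{(r)}$ depends only on $\theta$, taking the inner product with it gives
$$\sum_{j\ge0}\psi_ja_{k+j}=0\qquad(k\ge0).$$
The series $\sum\psi_jz^j$ converges for $|z|<d^r$. Write it as $Q(z)u(z)$, where $Q(z)=\sum_{j=0}^mq_jz^j$ is a non-zero polynomial and $u$ is holomorphic and zero-free near $\{|z|\le2\}$. The shift has norm $2$ on the space of sequences with $\sup_k2^{-k}|a_k|<\infty$. So $u$ of the shift is invertible there, and $\sum_{j=0}^mq_ja_j=0$.

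Now $a_0,\dots,a_m$ are polynomials in $x_{-m}$ of strictly increasing degrees. Thus $x_{-m}$ is a root of a fixed non-zero polynomial, and $x_0=f^m(x_{-m})$.
\end{proof}

Let $P$ be the union of the cycles of $f$ which meet $P_0$. It is finite, and may be empty.

\subsection{Entropy of the derivative}
Write $S=S^{(l)}$. For a probability measure $\mu$ on $\R$, let $H(\mu;t)$ be its entropy, in base $2$, for the partition into intervals $[j2^{-t},(j+1)2^{-t})$. We use the following standard facts freely. Translating or reflecting $\mu$, or moving its points by $O(2^{-t})$, changes $H(\mu;t)$ by $O(1)$. Convolution decreases it by at most $O(1)$. For $t'\ge t$, we have $-C\le H(\mu;t')-H(\mu;t)\le t'-t+C$.

We need Hochman's inverse theorem \cite[Theorem 2.7]{Ho} in the following form. It is obtained from the statement there by averaging over components and making a dyadic change of variable.

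\begin{thm}[Hochman]\label{thm:Ho}
Given a compact interval $I$, $\eta>0$ and $M\in\mathbb N$, there is $\delta>0$ such that the following holds for large $n$. Let $\mu,\fm$ be probability measures on $I$ with $H(\fm*\mu;n)<H(\mu;n)+\delta n$. Then all but $\eta n$ of the integers $1\le i\le n$ satisfy
$$H(\mu;i+M)-H(\mu;i)\ge(1-\eta)M\quad\text{or}\quad H(\fm;i+M)-H(\fm;i)\le\eta M .$$
\end{thm}

\begin{prop}\label{prop:entropy}
Let $\nu$ be ergodic with $\nu(P_0)=0$. If $\bx$ has law $\nu$ and is independent of $(\theta,w)$, then
$$H(w_1\mid\bx,\theta,S)\le\max\{0,\ \chi(\nu)-(l-1)\log d\}.$$
\end{prop}

\begin{proof}
In this proof logarithms are in base $2$, and all entropies of random variables are conditional on $(\bx,\theta)$. Put
$$\gamma_k=d^{-lk}a_k(\bx),\qquad t_k=-\log|\gamma_k|,\qquad \kappa=l\log d-\chi(\nu).$$
By Lemma~\ref{lem:dom} and \eqref{eq:chi}, $t_k\ge ck-C$, and $t_k/k\to\kappa>0$ almost everywhere and in $L^1$. Let $u=(w_1,\dots,w_k)$, let $G_k$ be the sum of the first $k$ terms of $S$, and put
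$$Z_k=\lfloor S/\gamma_k\rfloor,\qquad Y_k=\lfloor G_k/\gamma_k\rfloor,\qquad h_k=H(Z_k).$$
Note that $|Z_k-Y_k|\le C$. Let $\mu=\mu_{\bx,\theta}$ be the law of $S$ given $(\bx,\theta)$, and put $\bar H(\bx;t)=\int_0^1H(\mu_{\bx,\theta};t)\,d\theta$. Conditioning on $u$ in \eqref{eq:self} gives, for $t\ge-C$,
\begin{equation}\label{eq:super}
H(\mu;t_k+t)-H(\mu;t_k)\ge d^{-k}\sum_{u\in\Sigma^k}H(\mu_{\sigma^k\bx,\tau_u\theta};t)-C .
\end{equation}
So $\bar H(\bx;t_k)$ is a superadditive cocycle up to a constant, and it is at most $k\log d+C$. By Kingman's theorem, $h_k/k$ has a limit $\bar h$, and $\bar H(\bx;t)/t\to\beta:=\bar h/\kappa$ almost everywhere and in $L^1$.

By the chain rule, \eqref{eq:self} and invariance of $\nu$,
$$kH(w_1\mid S)=H(u\mid S)\le H(u\mid Z_k)\le k\log d-h_k+C .$$
Thus $H(w_1\mid S)\le\log d-\bar h$. This proves the proposition if $\bar h\ge\kappa$. We now assume $\beta<1$, and show that $\bar h=\log d$.

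\medskip\noindent\textbf{Claim 1.} For each $\eta>0$ there is $K$ such that, for large $n$ and any random probability measure $\fm$ on $[0,1]$, jointly distributed with $(\bx,\theta)$,
$$\E H(\fm;n)\le4\eta n+K\,\E\big[H(\fm*\mu;n)-H(\mu;n)\big].$$

Put $E_i=M^{-1}(H(\mu;i+M)-H(\mu;i))-\beta$. Let $k=k(i)$ be the least integer with $t_k\ge i$. Then $k\le Ci$ and $t_k-i\le t_1(\sigma^{k-1}\bx)$. Each value of $k$ occurs for at most $1+|t_1(\sigma^{k-1}\bx)|$ indices $i$.

Since $S$ is Lipschitz in $\theta$, for $k\ge M$ and $t=M$ the average in \eqref{eq:super} is $\bar H(\sigma^k\bx;M)+O(1)$. Hence the negative part of $E_i$ is at most $e_M(\sigma^{k-1}\bx)$, where
$$e_M(\bx)=\min\Big\{1,\ \Big|\frac{\bar H(\sigma\bx;M)}M-\beta\Big|+\frac{|t_1(\bx)|+C}M\Big\}.$$
The expected number of $i$ with $k(i)<M$ is finite, and $\frac1n\sum_{i\le n}\E E_i\to0$ by telescoping. Therefore
$$\limsup_{n\to\infty}\frac1n\sum_{i\le n}\E E_i^+\le C\int(1+|t_1|)\,e_M\,d\nu .$$
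The right side tends to $0$ as $M\to\infty$, by dominated convergence.

We may assume $\eta<(1-\beta)/2$. Choose $M$ so that the right side is less than $\eta^2$. For large $n$, the expected proportion of $i\le n$ with $E_i+\beta\ge1-\eta$ is then at most $\eta$. Take $\delta$ from Theorem~\ref{thm:Ho}. If $H(\fm*\mu;n)-H(\mu;n)<\delta n$, that theorem bounds $H(\fm;n)$ by $n$ times this proportion, plus $2\eta n+O(M)$. Otherwise we use $H(\fm;n)\le n+1$. Since the difference is always at least $-C$, the claim holds with $K=2/\delta$.

\medskip\noindent\textbf{Claim 2.} Put $v=\sigma^kw$. For each integer $Q\ge2$, we have $H(Z_{Qk}\mid Z_k,v)=o(k)$ as $k\to\infty$.

This is an analogue of \cite[Theorem 1.3]{Ho}. Let $m$ be large and $n=\lfloor\kappa m\rfloor$. Then $\E|t_m-n|=o(m)$ and $\E H(\mu;n)=\bar hm+o(m)$. For $i\ge k+n$ put
$$v'=(w_{k+1},\dots,w_i),\qquad\theta^*=\tau_{v'}\theta,\qquad S^*=S(\sigma^i\bx,\theta^*,\sigma^iw).$$
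As $|\theta^*-\theta_{-i}|\le2^{-n}$, we have
$$S/\gamma_i=Y_i+(G_i/\gamma_i-Y_i)+S^*+O(2^{-n}).$$
Given $(\bx,\theta,v',Y_i)$, the two middle terms are independent. Call their laws $\fm$ and $\mu^*=\mu_{\sigma^i\bx,\theta^*}$. The pair $(\sigma^i\bx,\theta^*)$ has the same law as $(\bx,\theta)$, and $v$ determines $v'$ and $S^*$. Hence, uniformly in $i$ and $k$,
\begin{align*}
h_{i+m}-h_i&\ge H(Z_{i+m}\mid Y_i,v')-C\ge\E H(\fm*\mu^*;n)-o(m),\\
H(Z_{i+m}\mid Z_i,v)&\le H(Z_{i+m}\mid Y_i,v)+C\le\E H(\fm;n)+o(m).
\end{align*}
By Claim 1,
$$H(Z_{i+m}\mid Z_i,v)\le4\eta\kappa m+K(h_{i+m}-h_i-\bar hm)+(K+1)\,o(m).$$
Sum this over $i=k+n,\ k+n+m,\dots$ up to $Qk$. The middle terms telescope to $o(k)$, and the scales omitted at the two ends contribute a quantity bounded in terms of $m$. Divide by $k$, and let $k\to\infty$, then $m\to\infty$, then $\eta\to0$. This proves Claim 2.

\medskip
Next, for almost every $\bx$ and every $\theta$, the function $S^{(r)}(\bx,\theta,\cdot)$ is non-constant. Otherwise \eqref{eq:self} shows that $S^{(r)}(\sigma^k\bx,\tau_u\theta,\cdot)$ is constant for all $k$ and $u\in\Sigma^k$. By recurrence of $\bx$ and continuity, $S^{(r)}(\bx,\theta',\cdot)$ is then constant for all $\theta'$. Lemma~\ref{lem:res} gives $x_0\in P_0$, which has probability zero.

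Fix $Q$ such that $|\gamma_{Qk}/\gamma_k|\le d^{-k}$ for large $k$. Take independent copies $v^1,\dots,v^t$ of $v$, and let $Z^i$ be the value of $Z_{Qk}$ at the word $uv^i$. Put
$$\Gamma_{ij}(y)=S(\sigma^k\bx,y,v^i)-S(\sigma^k\bx,y,v^j),$$
and let $\mathcal T$ be the event that $|\Gamma_{ij}'(\tau_u\theta)|\ge\eta$ for some $i,j$. Its probability does not depend on $k$. By the previous paragraph, this probability is as close to $1$ as we wish if $t$ is large and $\eta$ is small.

By \eqref{eq:self}, $Z^i-Z^j$ determines $\Gamma_{ij}(\tau_u\theta)$ up to $O(d^{-k})$. Since $S^{(r)}$ is uniformly continuous, we can cut $[0,1]$ into boundedly many intervals on which $\Gamma_{ij}'$ varies by at most $\eta/2$. The points $\tau_u\theta$ are $d^{-k}$-separated. So on $\mathcal T$, the $Z^i$ and $v^i$ together leave only boundedly many possibilities for $u$. As the $v^i$ are independent of $u$,
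$$H(u\mid Y_k)\le\sum_{i=1}^tH(Z^i\mid Y_k,v^i)+O_{t,\eta}(1)+\PP(\mathcal T^c)\,k\log d .$$
The sum is $o(k)$ by Claim 2, and the left side is $k\log d-h_k+O(1)$. Hence $\bar h=\log d$.
\end{proof}

A \emph{predictor} is a continuous function $\mathsf p(\cdot\mid x_{-m_0},\theta,s)$ on $B\times[0,1]\times\R$, for some $m_0$, whose values are positive probability vectors on $\Sigma$. Put $\kappa_1=\log(2/R)>0$.

\begin{cor}\label{cor:pred}
Let $\zeta:B\to[0,1]$ be continuous and equal to $1$ on $P$, and let $\eta>0$. There is a predictor such that every invariant measure $\nu$ satisfies
$$h(\nu)+\E_\nu\big[-\log\mathsf p(w_1\mid x_{-m_0},\theta,S)\big]-\kappa_1\int\zeta\,d\nu\le\log d-\kappa_1+\eta .$$
\end{cor}

\begin{proof}
For fixed $\nu$, the infimum of the middle term over all predictors is $H_\nu(w_1\mid\bx,\theta,S)$, by density of continuous functions of finitely many coordinates. This quantity is the $\nu$-integral of a function of $\bx$.

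We check that the infimum of the left side is at most $\log d-\kappa_1$. It suffices to consider ergodic $\nu$. If $\nu(P_0)>0$, then $\nu$ is carried by $P$ and the bound is clear. Otherwise Proposition~\ref{prop:entropy} and \eqref{eq:chi} give the bound $\log R$ for $l=2$, and $2\log R$ for $l=1$. Both suffice, since $d\ge4$ when $l=1$.

The predictors form a convex set, on which the left side is convex. In $\nu$ it is affine and upper semicontinuous, because entropy is upper semicontinuous for $C^\infty$ maps \cite{N}. The minimax theorem \cite{Fan} allows us to exchange $\inf_{\mathsf p}$ and $\sup_\nu$.
\end{proof}

\subsection{Curves near the exceptional cycles}
Near $P$ the first order approximation may carry no information, so we work with $F$ itself. For $p\in P$ choose a small complex disc $U_p$ centered at $p$, and put $V_p=U_p\cap\R$ and $V=\bigcup_pV_p$. The cycles are repelling, so we can choose the radii as follows. For all small complex $\alpha$ and all $\theta$, a branch of $x\mapsto\sqrt{a+\alpha\phi(\theta)-x}$ maps $U_{f(p)}$ into $U_p$, and it is a uniform contraction once the discs are rescaled to unit size. We also require that the closed discs be disjoint, that $\overline V\subset B\setminus\{0\}$, and that $f(\overline{V_p})$ meet $\overline{V_{p'}}$ only if $p'=f(p)$.

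Given $\theta$, $w$ and a point $x$ of a disc, these branches define a backward orbit $(\theta_{-j},x_{-j})$ of $F$ with $x_0=x$. Put
$$\mathcal S(\theta,x,w)=\sum_{j\ge1}d^{-j}f'(x_{-1})\cdots f'(x_{-j+1})\,\phi'(\theta_{-j}).$$
For small discs the series converges geometrically, by Lemma~\ref{lem:dom} applied to the cycles. It is holomorphic in $(\alpha,x)$ and uniformly Lipschitz in $x$.

\begin{lem}\label{lem:cycle}
Given $\rho_0>0$, the following holds for small $\alpha>0$. If $x\in V$ and $\operatorname{dist}(x,P)\ge\rho_0$, then for all $\theta\in[0,1]$, $s\in\R$ and $\rho>0$,
$$\PP\{w:\ |\mathcal S(\theta,x,w)-s|\le\rho\}\le C\rho^{c}.$$
\end{lem}

\begin{proof}
Let $x\in V_p$. All depths below are multiples of the period of $p$. Let $y_\alpha(\theta)\in U_p$ be the unique point whose forward orbit over $\theta$ stays in the discs. It is holomorphic in $\alpha$, continuous in $\theta$, and equal to $p+O(\alpha)$. The numbers $z_j=x_{-j}-y_\alpha(\theta_{-j})$ satisfy
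\begin{equation}\label{eq:z}
|z_0|\ge\rho_0/2,\qquad4^{-i}|z_j|\le|z_{j+i}|\le e^{-ci}|z_j| .
\end{equation}
Consider
$$\Delta(\alpha,z)(\theta,w,w')=\mathcal S(\theta,y_\alpha(\theta)+z,w)-\mathcal S(\theta,y_\alpha(\theta)+z,w').$$
This is a holomorphic function of $(\alpha,z)$ near $(0,0)$, with values in the continuous functions of $(\theta,w,w')$. Suppose $\Delta(0,z)=0$ for a real $z$. Differentiating in $\theta$ and using Lemma~\ref{lem:res}, we get $p+z\in P_0$. So $\Delta(0,\cdot)$ vanishes to a finite order $i_0\ge0$ at $0$. Expanding the lower Taylor coefficients in $\alpha$, we can write
$$\Delta(\alpha,z)=\sum_{i\in I}\alpha^{n_i}z^i\big(e_i+O(|\alpha|+|z|)\big).$$
Here $i_0\in I\subset\{0,\dots,i_0\}$, $n_{i_0}=0$, and the $e_i$ are non-zero continuous functions. Choose $\eta>0$ and a depth $M$ such that, for each $i\in I$, we have $|e_i|\ge\eta$ on a set $J_i\times[v_i]\times[v_i']$. Here $J_i$ is a closed $d$-adic interval of length $d^{-M}$, and $[v_i]$, $[v_i']$ are cylinders of depth $M$.

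Fix a large constant $K$. Call a cylinder of depth $j$ \emph{regular} if $|z_j|\le1/K$ and one monomial $\alpha^{n_i}t^i$ exceeds $K$ times each of the others for all $t\in[4^{-M}|z_j|,|z_j|]$. The remaining values of $|z_j|$ lie in boundedly many intervals of the form $[t,Ct]$. By \eqref{eq:z}, each $w$ lies in at most $C$ cylinders that are not regular.

Take a regular cylinder of depth $j$, with dominant index $i$. Extend it by $M$ letters so that $\theta_{-j-M}\in J_i$, and then by $v_i$ or by $v_i'$. The values of $\mathcal S(\theta,x,\cdot)$ on the two resulting cylinders differ by at least
$$d^{-j-M}|f'(x_{-1})\cdots f'(x_{-j-M})|\cdot\tfrac\eta2|z_{j+M}|^{i_0}\ge e^{-C(j+1)}.$$
If $j\le c\log(1/\rho)-C$, one of these two cylinders therefore misses the set $\Omega$ in the statement.

Let $\mathcal N_n(w)$ be the number of regular cylinders containing $w$ at depths $0,2M,\dots,2M(n-1)$. Multiply $(1-d^{-2M})^{-\mathcal N_n}$ by the indicator that the cylinder of $w$ of depth $2Mn$ meets $\Omega$. The result is a supermartingale in the above range of depths. As $\mathcal N_n\ge n-C$, we obtain $\PP(\Omega)\le(1-d^{-2M})^{n-C}$ with $n\ge c\log(1/\rho)-C$.
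\end{proof}

\section{Recurrence to small neighborhoods of the critical circle}

We return to the orbit $(\theta_j,x_j)$ of a uniformly distributed point on an admissible curve $X$. We show that the next return is late with definite probability, and that deep returns are rare.

\subsection{Early returns}\label{sub:early}
Fix $\eps\in(0,1/4]$ and put $N=N(\alpha)$. A time $j$ is a \emph{return} if $|\bar x_j|\le2\sqrt\alpha$. This event is $\cP_j$-measurable. At a return $|x_j|\le3\sqrt\alpha$, and at other times $|x_j|\ge\sqrt\alpha$. By Lemma~\ref{lem:shadow}, consecutive returns differ by more than $N+1$.

\begin{prop}\label{prop:early}
There are $\kappa_2,\kappa_3>0$, independent of $\eps$, such that the following holds for small $\alpha$. If $|X|\le2\alpha^{0.6}$, then with probability at least $\kappa_3$ there is no return in $[1,N+\kappa_2L]$.
\end{prop}

\begin{proof}
Consider the continuous function
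$$W(\theta)=\sum_{j\ge0}\phi(d^j\theta)/D_j .$$
As in \cite{HS}, it is non-constant: if $n$ is the least positive integer with $\hat\phi(n)\ne0$, then $\hat W(n)=\hat\phi(n)$. So for some $k$ the function $\Psi(\theta)=W(\theta+d^{-k})-W(\theta)$ is not identically zero. It has mean zero, and it is $C^1$ because the terms with $j\ge k$ cancel. Hence $|\Psi'|\ge c$ on some interval $J$.

Let $\kappa_2\le1/10$. Suppose that $\theta$ and $\tilde\theta$ have the same first positive return $n\le N+\kappa_2L$, and that $x_i$ and $\tilde x_i$ have the same sign for $N<i<n$. With $\Pi_j=\prod_{i=1}^j(-x_i-\tilde x_i)$ we have the identity
\begin{equation}\label{eq:diff}
\sum_{j=0}^{n-1}\frac{\phi(\theta_j)-\phi(\tilde\theta_j)}{\Pi_j}
=\frac{x_n-\tilde x_n}{\alpha\Pi_{n-1}}+\frac{x_0^2-\tilde x_0^2}{\alpha}.
\end{equation}
For $N<i<n$ we have $|x_i+\tilde x_i|\ge2|x_i\tilde x_i|^{1/2}$. So Lemmas~\ref{lem:shadow} and~\ref{lem:exp} give $|\Pi_{n-1}|\ge c\alpha^{-3/4}$, and the right side of \eqref{eq:diff} is $O(\alpha^{0.2})$.

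On the left side we distinguish three ranges of $j$.
\begin{itemize}
\item For $j\le L/4$, Lemma~\ref{lem:shadow} gives $D_j/\Pi_j=1+O(L\sqrt\alpha)$.
\item For $L/4<j\le N$, it gives $|\Pi_j|\ge|D_j|/2\ge ce^{cj}$.
\item For $N<j<n$, we have $|\Pi_j|\ge4^{N-n}|\Pi_{n-1}|\ge\alpha^{-1/2}$.
\end{itemize}
It follows that $|W(\theta)-W(\tilde\theta)|\le\alpha^{\kappa_0}$, where $\kappa_0>0$ depends only on $f$.

Thus the values of $W$ at points with a return in $[1,N+\kappa_2L]$ lie in at most $2^{\kappa_2L}$ intervals of length $\alpha^{\kappa_0}$. If both $\theta$ and $\theta+d^{-k}$ have such a return, then $\Psi(\theta)$ lies in one of $4^{\kappa_2L}$ intervals of length $2\alpha^{\kappa_0}$. These $\theta$ fill at most $C4^{\kappa_2L}\alpha^{\kappa_0}$ of $J$, which is less than $|J|/2$ if $\kappa_2$ and $\alpha$ are small. We may take $\kappa_3=|J|/4$.
\end{proof}

\subsection{Deep returns}

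\begin{prop}\label{prop:deep}
For small $\alpha$, every admissible curve and all integers $n\ge q\ge1$,
$$\PP\{|x_n|\le\alpha e^{-q}\}\le Cq^{-20}.$$
\end{prop}

\begin{proof}
We may assume that $q$ is large. Put $T=\lceil K\log q\rceil\le q$, where the constant $K$ is chosen at the end. Conditioning on $\cP_{n-T}$, we may assume $n=T$.

Let $E$ be the set where $|x_T|\le\alpha e^{-q}$ and where, for all $0\le j\le T$ and all integers $t\ge q^{1/3}$,
\begin{equation}\label{eq:reg}
|x_j|\le\alpha e^{-t}\quad\Longrightarrow\quad|s_j|\le e^{-t/9}.
\end{equation}
By Lemma~\ref{lem:flat}, condition \eqref{eq:reg} fails on a set of measure $O(q^{-20})$. It remains to estimate $\PP(E)$.

\medskip\noindent\textbf{Claim.} Let $\alpha$ be small and $q$ large in terms of $K$. Suppose that $\theta,\tilde\theta\in E$ satisfy $\theta_j=\tilde\theta_j$, and that $x_i$ and $\tilde x_i$ have the same sign for $j\le i<T$. Then $|x_j-\tilde x_j|+|s_j-\tilde s_j|\le e^{-T}$.

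Write $e^{-q_i}=|x_i-\tilde x_i|+|s_i-\tilde s_i|$. Then $q_T\ge q/10$ by \eqref{eq:reg}. Put $y_i=\max(|x_i|,|\tilde x_i|)$. For $j\le i<T$ we have $x_i^2-\tilde x_i^2=\tilde x_{i+1}-x_{i+1}$. Together with \eqref{eq:rec}, this gives
\begin{equation}\label{eq:back}
e^{-q_i}\le Cy_i^{-3}e^{-q_{i+1}}.
\end{equation}

Call $i$ \emph{deep} if $|x_i|<\sqrt\alpha$. The time $T$ is deep. By Lemma~\ref{lem:exp}, the product of $|f'(x_i)|$ over each maximal run of other times is at least $c$. Since $|f'|\le4$, the sum of $\log^+(1/|x_i|)$ over these times is at most $CT$. By \eqref{eq:back}, they decrease $q_i$ by at most $CT$ in total.

Deep times are more than $L/2$ apart, by Lemma~\ref{lem:shadow}. Let $i<T$ be deep, so that $L\le2T$, and suppose $q_{i+1}\ge\sqrt q$. If $y_i\ge e^{-q_{i+1}/6}$, then \eqref{eq:back} gives $q_i\ge q_{i+1}/2-C$. Otherwise $y_i\le\alpha e^{-q_{i+1}/12-1}$, and \eqref{eq:reg} gives $q_i\ge q_{i+1}/108-C$. In both cases $q_i\ge q_{i+1}/200$.

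There are at most $2T/L$ such times, and $200^{2T/L}\le q^{1/4}$ for small $\alpha$. By downward induction, $q_i\ge q^{3/4}/10-CT\ge\sqrt q\ge T$. This proves the claim.

\medskip
Given $\theta_T$, the point $\theta$ is determined by the word $(\omega_0,\dots,\omega_{T-1})$, which is uniformly distributed. We shall count the words leading to $E$.

Let $\eta$ be small and $n_1$ large. Choose a continuous $\zeta:B\to[0,1]$, equal to $1$ on $P$, such that $\zeta(x_j)>0$ implies $x_j,\dots,x_{j+n_1}\in V$ for small $\alpha$. If $P=\emptyset$, take $\zeta=0$. Let $E_1$ be the part of $E$ where $\sum_{j<T}\zeta(x_j)>(1-\eta)T$, and let $E_2=E\setminus E_1$.

\medskip\noindent\emph{The set $E_1$.} A \emph{stretch} is a maximal interval of times $[i,j]\subset[0,T]$ during which the orbit is in $V$, provided that $j-i\ge n_1$. Since $x_T\notin V$, we have $x_{j+1}\notin V$, so $x_j$ is at a definite distance $\rho_0$ from $P$. On $E_1$, at least $(1-\eta)T$ of the steps $t\to t+1$ lie inside stretches.

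Fix $\theta_T$ and the list of stretches, and choose the digits $\omega_t$ and the signs of the $x_t$ backwards in time. A step outside the stretches allows at most $2d$ choices. When we arrive at a stretch $[i,j]$, the claim determines $(x_j,s_j)$ up to $e^{-T}$, and the cycle then determines the signs in the stretch. By \eqref{eq:rec},
$$s_j^{(1)}=\mathcal S(\theta_j,x_j,w)+O(e^{-c(j-i)})$$
for every $w$ beginning with $\omega_{j-1},\dots,\omega_i$. Apply Lemma~\ref{lem:cycle} at one of the possible values of $(x_j,s_j^{(1)})$. It leaves at most $Cd^{j-i}e^{-c(j-i)}$ choices for these digits, with constants independent of $\eta$ and $n_1$. Hence
$$\PP(E_1)\le\sum_{k\le2T/n_1}\binom{T+1}{k}\,C^{T/n_1}\,2^{\eta T}e^{-c(1-\eta)T}.$$
We now fix $\eta$ small and $n_1$ large, so that $\PP(E_1)\le Ce^{-cT}$.

\medskip\noindent\emph{The set $E_2$.} Put $\eta'=\kappa_1\eta/16$, and take the predictor of Corollary~\ref{cor:pred} for $\zeta$ and $\eta'$. Let $m\ge m_0$ be large. For $y\in B$, let $S_m$ be the sum of the first $m$ terms of $S$, computed with $x_{-j}=f^{m-j}(y)$. Define continuous functions on $B$ by
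$$\Phi(y)=\E\big[-\log\mathsf p(w_1\mid f^{m-m_0}(y),\theta,S_m)\big],\qquad\varphi=\Phi-\kappa_1\zeta .$$
For large $m$, every invariant $\nu$ satisfies
\begin{equation}\label{eq:press}
h(\nu)+\int\varphi\,d\nu\le\log d-\kappa_1+2\eta'.
\end{equation}

For $m\le j\le T$, put $\xi_j=-\log\mathsf p(\omega_{j-1}\mid x_{j-m_0},\theta_j,s_j^{(l)})$. These variables are uniformly bounded. By \eqref{eq:rec}, if $m$ is large and then $\alpha$ is small, we have
$$\E[\xi_j\mid\cP_{j-m}]\le\Phi(x_{j-m})+\eta',\qquad\big|\xi_j-\E[\xi_j\mid\cP_{j+m}]\big|\le\eta'.$$
Along each residue class of $j$ modulo $2m$, the variables $\E[\xi_j\mid\cP_{j+m}]-\E[\xi_j\mid\cP_{j-m}]$ are martingale differences. By Azuma's inequality,
\begin{equation}\label{eq:typ}
\sum_{j=m}^T\xi_j\le\sum_{j=m}^T\Phi(x_{j-m})+3\eta'T
\end{equation}
outside a set of measure $Ce^{-cT}$.

Fix $\theta_T$ and a word $\mathbf b$ of signs for $x_0,\dots,x_{T-1}$. Let $E_{\mathbf b}$ be the set of digit words leading to $E$ with these signs. Suppose that two of them share the suffix $(\omega_j,\dots,\omega_{T-1})$. By the claim, their pairs $(x_j,s_j)$ are $e^{-T}$-close. Their points $x_{j-m_0}$ are also close, because equal signs give
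$$|x_i-\tilde x_i|^2\le|x_{i+1}-\tilde x_{i+1}|+2\alpha .$$
Choose one representative for each suffix, and evaluate $\mathsf p$ at its data. This gives a probability vector for $\omega_{j-1}$ that depends only on the suffix. For large $T$ and small $\alpha$, it gives the digit $\omega_{j-1}$ of each word with that suffix a weight of at least $e^{-\xi_j-\eta'}$. The products of these weights over $m\le j\le T$ sum to at most $d^m$. Therefore
$$\sum_{E_{\mathbf b}}\exp\Big(-\sum_{j=m}^T\xi_j\Big)\le d^me^{\eta'T}.$$
So the number of words leading to $E_2$ and satisfying \eqref{eq:typ} is at most
\begin{equation}\label{eq:count}
Ce^{4\eta'T+\kappa_1(1-\eta)T}\sum_{\mathbf b}\sup\exp\sum_{j<T}\varphi(x_j),
\end{equation}
where the supremum is over $\alpha$-orbits with signs $\mathbf b$.

To bound the last sum, consider the compact system of pairs $(y,\mathbf b)\in B\times\{\pm1\}^{\mathbb N_0}$ with $b_if^i(y)\ge0$ for all $i$. An orbit meets $0$ at most once, so this is an at most two-to-one extension of $f|B$. By the variational principle and \eqref{eq:press}, some $k$ satisfies
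$$\sum_{\mathbf b\in\{\pm1\}^k}\ \sup_{y:\,b_if^i(y)\ge0}\exp\sum_{i<k}\varphi(f^i(y))\le e^{(\log d-\kappa_1+3\eta')k}.$$
By compactness, for small $\alpha$ the same holds for $\alpha$-orbits of length $k$, with $4\eta'$ in place of $3\eta'$. Cutting $[0,T)$ into blocks of length $k$, we bound \eqref{eq:count} by
$$Cd^Te^{(8\eta'-\kappa_1\eta)T}=Cd^Te^{-\kappa_1\eta T/2}.$$

We have shown that $\PP(E)\le Ce^{-cT}$, with $c$ independent of $K$. Taking $K=20/c$ finishes the proof.
\end{proof}

\section{Exclusion of bad values}

It remains to compare the gain from late returns with the loss from deep ones.

\begin{prop}\label{prop:key}
There is $\chi_0\in(0,\log2)$ such that the following holds for small $\alpha$. For every admissible curve and almost every $\theta$, either $x_j=0$ for some $j$, or
$$\liminf_{n\to\infty}\frac1n\sum_{j<n}\log|f'(x_j)|\ge\chi_0 .$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
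Horizontal curves in $\T\times B$ are admissible. In each fiber, only countably many points have an orbit that meets $x=0$. So Proposition~\ref{prop:key} and Fubini's theorem give the bound almost everywhere in $\T\times B$. Preimages of null sets under $F$ are null, so it also holds for almost every orbit that enters $\T\times B$. Along the remaining orbits $|f'|>2$. Finally, $DF^n$ multiplies the horizontal component of any vector by $d^n$.
\end{proof}

We shall use a simple law of large numbers.

\begin{lem}\label{lem:lln}
Let $m_j=O(j^{1/10})$ be positive integers. Suppose that $\Xi_j$ is $\cP_{j+m_j}$-measurable, $|\Xi_j|\le m_j$ and $\E[\Xi_j\mid\cP_{j-m_j}]=0$, where $\cP_i$ is trivial for $i\le0$. Then $\sum_{j\le n}\Xi_j=o(n)$ almost everywhere.
\end{lem}

\begin{proof}
For $i,j\le n$ we have $\E\,\Xi_i\Xi_j=0$ unless $|i-j|=O(n^{1/10})$. So the sum has second moment $O(n^{1.3})$. Chebyshev's inequality and the Borel--Cantelli lemma give the result along $n=k^2$. The terms between $k^2$ and $(k+1)^2$ contribute $O(k^{1.2})$.
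\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $\eps$ and $N$ be as in \S\ref{sub:early}. We consider orbits that avoid $x=0$, and write $k=k(n)\le n/N+1$ for the number of returns before time $n$. The terms $o(n)$ below may depend on $\alpha$ and $\theta$.

If $j<j'$ are consecutive returns, Lemmas~\ref{lem:shadow} and~\ref{lem:exp} give
$$\prod_{i=j}^{j'-1}|f'(x_i)|\ge c\,|x_j|\,\alpha^{\eps-1}\lambda^{j'-j-N}.$$
The first and last pieces of the orbit are handled by the first bound in Lemma~\ref{lem:exp}. Hence
\begin{equation}\label{eq:total}
\sum_{j<n}\log|f'(x_j)|\ge(n-kN)\log\lambda+\sum_{\text{returns }j<n}\log\frac{|x_j|}\alpha-k(\eps L+C)-o(n).
\end{equation}

We first estimate the loss. By Proposition~\ref{prop:deep} and the Borel--Cantelli lemma, almost every orbit satisfies $|x_j|>\alpha e^{-j^{1/10}}$ for large $j$. Let $A_{j,q}$ be the union of the elements of $\cP_{j+2q}$ that meet $\{|x_j|\le\alpha e^{-q}\}$. On $A_{j,q}$ we have $|x_j|\le(1+A)\alpha e^{-q}$, so Proposition~\ref{prop:deep} gives $\PP(A_{j,q}\mid\cP_{j-q})\le Cq^{-20}$. Fix a large integer $q_0$, and apply Lemma~\ref{lem:lln} to
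$$\Xi_j=\sum_{q_0\le q\le j^{1/10}}\big(1_{A_{j,q}}-\PP(A_{j,q}\mid\cP_{j-q})\big).$$
At a return, $\log^+(\alpha/|x_j|)$ is at most $q_0$ plus the number of $q\ge q_0$ with $|x_j|\le\alpha e^{-q}$. Thus, almost everywhere,
\begin{equation}\label{eq:loss}
\sum_{\text{returns }j<n}\log^+\frac\alpha{|x_j|}\le q_0k+Cq_0^{-19}n+o(n).
\end{equation}

We now estimate the gain. Call a return $j$ \emph{good} if $|\bar x_j|>\alpha^{0.6}$, or if there is no return in $(j,j+N+\kappa_2L]$. By Proposition~\ref{prop:early}, a return at time $j$ is good with probability at least $\kappa_3$, conditionally on $\cP_j$. By Lemma~\ref{lem:lln}, almost every orbit has at least $\kappa_3k-o(n)$ good returns before time $n$.

A good return of the first kind has $\log(|x_j|/\alpha)\ge0.3L$. One of the second kind contributes at least $\kappa_2L$ to $n-kN$. Since $N\le CL$, there is $\kappa_4>0$, independent of $\eps$ and $\alpha$, such that
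\begin{equation}\label{eq:gain}
\tfrac12(n-kN)\log\lambda+\sum_{\text{returns }j<n}\log^+\frac{|x_j|}\alpha\ge\kappa_4kN-o(n).
\end{equation}

Put $\chi_1=\min(\kappa_4,\frac12\log\lambda)$. Combine \eqref{eq:total}, \eqref{eq:loss} and \eqref{eq:gain}, and use $N\ge L/2$. Almost everywhere,
$$\liminf_{n\to\infty}\frac1n\sum_{j<n}\log|f'(x_j)|\ge\chi_1-2\eps-Cq_0^{-19}-\frac{2(q_0+C)}{L}.$$
Choose $\eps$ small, then $q_0$ large, and then $\alpha$ small. The right side is then at least $\chi_1/2$.
\end{proof}

\begin{thebibliography}{LPTX}

\bibitem[AM]{AM} A. Avila and C. G. Moreira, \emph{Statistical properties of unimodal maps: the quadratic family}, Ann. of Math. 161 (2005), 831--881.

\bibitem[BC]{BC} M. Benedicks and L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991), 73--169.

\bibitem[BST]{BST} J. Buzzi, O. Sester and M. Tsujii, \emph{Weakly expanding skew-products of quadratic maps}, Ergodic Theory Dynam. Systems 23 (2003), 1401--1414.

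\bibitem[Fan]{Fan} K. Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. U.S.A. 39 (1953), 42--47.

\bibitem[Gao]{Gao} R. Gao, \emph{Viana maps driven by Benedicks--Carleson quadratic maps}, Trans. Amer. Math. Soc. 374 (2021), 1449--1495.

\bibitem[GS]{GS} R. Gao and W. Shen, \emph{Analytic skew-products of quadratic polynomials over Misiurewicz--Thurston maps}, arXiv:1207.2702.

\bibitem[Gu]{Gu} J. Guckenheimer, \emph{Sensitive dependence to initial conditions for one-dimensional maps}, Comm. Math. Phys. 70 (1979), 133--160.

\bibitem[Ho]{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014), 773--822.

\bibitem[HMS]{HMS} V. Horita, N. Muniz and O. Sester, \emph{Building expansion for generalizations of Viana maps}, arXiv:2312.00906.

\bibitem[HS]{HS} W. Huang and W. Shen, \emph{Analytic skew products of quadratic polynomials over circle expanding maps}, Nonlinearity 26 (2013); arXiv:1209.2570.

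\bibitem[LPTX]{LPTX} J. Li, W. Pan, Y. Tong and D. Xu, \emph{Dimensions of surface repellers and attractors of non-linear planar IFSs}, arXiv:2608.30744.

\bibitem[MS]{MS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[N]{N} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989), 215--235.

\bibitem[Ren]{Ren} H. Ren, \emph{A dichotomy for the dimension of SRB measure}, arXiv:2208.04576.

\bibitem[Sch]{Sch} D. Schnellmann, \emph{Non-continuous weakly expanding skew-products of quadratic maps with two positive Lyapunov exponents}, Ergodic Theory Dynam. Systems 28 (2008), 245--266.

\bibitem[Ts]{Ts} M. Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity 14 (2001), 1011--1027.

\bibitem[V]{V} M. Viana, \emph{Multidimensional nonhyperbolic attractors}, Publ. Math. IH\'ES 85 (1997), 63--96.

\end{thebibliography}

\end{document}
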